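# Generating mixed elliptic motives: torsion points and arithmetic derivations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hain and Matsumoto conjectured that the fundamental Lie algebra of universal mixed elliptic motives acts faithfully on the fundamental Lie algebra of the once-punctured torus. We prove the form of this conjecture in which torsion points may be removed along with the origin. The variation of mixed Hodge structure of every universal mixed elliptic motive is obtained, by tensor operations and subquotients, from constants and the unipotent fundamental group of $E\setminus E[N]$ for some $N$.

For this purpose we determine all relations among the analogues of Tsunogai's derivations and of the arithmetic parts of zeta generators, taken at all levels at once. They are generated by relations with quadratic leading terms, of the kind found by Pollack in level one. The main ingredient is a vanishing theorem for the homology of $GL_n(\mathbb Q)$ with $n\ge3$.

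## 1 Introduction

By a theorem of Brown [1], the fundamental group of the thrice-punctured sphere generates all mixed Tate motives over $\mathbb Z$. The corresponding category in genus one is the category $MEM$ of Hain and Matsumoto [2]. Its Lie algebra acts on ${\rm Lie}[a,b]$ through the algebra $\mathfrak u$ of Tsunogai's derivations $\epsilon_k^{(j)}$ and through the zeta generators $\sigma_w$. Dorigoni et al. [3] gave a canonical choice of the $\sigma_w$ and of their $\mathfrak{sl}_2$-invariant arithmetic parts $z_w$.

Two questions underlie this subject. The first, recalled in section 5.2 of [3], is whether the action is faithful, that is, whether the punctured torus sees all mixed elliptic motives. The second is whether the known relations among the derivations, starting with $[\epsilon_4,\epsilon_{10}]=3[\epsilon_6,\epsilon_8]$, generate all relations. In this work we answer both questions for the tower of elliptic curves punctured at their torsion points.

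### 1.1 Generation by torsion points

Let $\mathbb H$ be the first homology of the universal elliptic curve. An *Eisenstein variation* on a modular curve is an admissible variation of rational mixed Hodge structure whose weight-graded pieces are sums of the $S^k\mathbb H(r)$. The Hodge realization of an object of $MEM$ is an Eisenstein variation on $\mathcal M_{1,1}$. The unipotent fundamental group of $E\setminus E[N]$, based at another torsion point, gives a projective system of Eisenstein variations of higher level.

**Theorem 1.1.1.** *Let $\mathbb V$ be an Eisenstein variation on $\mathcal M_{1,1}$. There is an $N$ such that $\mathbb V$, pulled back to a suitable modular curve, belongs to the Tannakian category generated by constant mixed Hodge structures and by ${\rm Lie}\,\pi_1^{\rm un}(E\setminus E[N])$.*

Hence every combination of iterated Eisenstein integrals that occurs as a period of a universal mixed elliptic motive is a polynomial in periods of these fundamental groups, that is, in elliptic multizeta values twisted by torsion points.

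**Remark 1.1.2.** The conjecture of Hain and Matsumoto amounts to the assertion that $N=1$ suffices for every object of $MEM$. We do not prove this sharper statement, and we give no bound on $N$.

### 1.2 The relations among the derivations

In section 2 we define a Lie algebra $\mathfrak o$ of outer derivations of the whole tower, filtered by depth. In section 5 we single out three families in it.

- The *geometric derivations* form a space $\mathfrak e$, with one $\mathfrak{sl}_2$-multiplet dual to each holomorphic Eisenstein series of weight $\ge2$ and any level. They generate the monodromy algebra $\mathfrak u_\infty$ of the tower, whose image in level one is $\mathfrak u$.
- For each prime $p$ there is a derivation $\kappa_p$ dual to $\log p$. These span a space $\mathfrak k$.
- For each $w\ge2$ and each primitive Dirichlet character $\chi$ with $\chi(-1)=(-1)^{w-1}$ there is an *arithmetic derivation* $z_{w,\chi}$. Like $z_w$, it is an $\mathfrak{sl}_2$-singlet of degree $2w$.

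The space $\mathfrak g_1=\mathfrak e\oplus\mathfrak k$ has depth one, and the $z_{w,\chi}$ have depth two. Let ${\rm Rel}\subset\Lambda^2\mathfrak g_1$ be the kernel of the explicit Ihara bracket (2.2).

**Theorem 1.2.1.** *The Lie algebra $\mathfrak l\subset\mathfrak o$ generated by these three families has the following properties.*

*(i) It is a semi-direct product $\mathfrak u_\infty\rtimes{\rm Lie}[\kappa_p,z_{w,\chi}]$, and the second factor is free.*

*(ii) Its depth-graded Lie algebra is ${\rm Lie}[\mathfrak g_1,z_{w,\chi}]/({\rm Rel})$. Every element of ${\rm Rel}$ is the leading term of a relation in $\mathfrak l$, and these relations generate all relations.*

*(iii) One has $H^i(\mathfrak l)=0$ for $i\ge3$.*

**Remark 1.2.2.** In level one, Pollack [4] classified the quadratic leading terms by period polynomials. Their lifting to true relations is treated in [2, 5, 6]. The geometric derivations of higher level appear in the KZB connection of Calaque and Gonzalez [7], see also Hopper [8]. Goncharov [9] related the weight-two part at higher level to modular symbols. We know of no earlier determination of all relations in an algebra of elliptic derivations.

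### 1.3 Method and outlook

The link between depth $n$ and $GL_n$ is due to Goncharov [9, 10]. Charlton, Radchenko and Rudenko [11] formulated it through the Steinberg modules of $\mathbb Q$, whose Koszul property was proved by Miller, Nagpal and Patzt [12]. Kupers, Rudenko and Sierra [13] combined these modules with the homology of general linear groups to study mixed Tate motives. Section 3 builds on these ideas. It introduces an algebra whose cohomology in rank $n$ controls the relations in depth $n$.

Section 4 uses automorphic forms to show that this cohomology vanishes for $n\ge3$. Section 5 treats depths one and two by computing periods, and section 6 proves the two theorems.

The use of all levels allows us to work with $GL_n(\mathbb Q)$ instead of $GL_n(\mathbb Z)$. Reaching $N=1$ by this route would require a substitute over $\mathbb Z$ for Proposition 3.2.1.

## 2 Background on derivations at torsion points

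In this section we introduce the tower, its depth filtration and its Hodge theory. Coefficients are complex unless stated otherwise. Duals of discrete vector spaces carry their linearly compact topology. In such spaces all spans, tensor products, free Lie algebras and ideals are completed, and duals are continuous.

### 2.1 Quasi-polynomials

Put $\Lambda=\mathbb Za\oplus\mathbb Zb$, $H=\Lambda\otimes\mathbb Q$ and $K=GL_2(\widehat{\mathbb Z})$. For a finite-dimensional rational vector space $V$ let
$$M(V)=\mathcal S(V\otimes H\otimes\mathbb A_f)\otimes{\rm Pol}(V\otimes H),$$
where $\mathcal S$ denotes locally constant functions of compact support. Its elements are the functions on $V\otimes H$ that are supported on a lattice and polynomial on the cosets of a smaller lattice. The group $K$ acts on the first factor, $GL(H)$ on the second, and $GL(V)$ on both. We write $M=M(\mathbb Q)$, and a subscript $0$ denotes functions vanishing at the origin.

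By Poisson summation, the Fourier transform of $\sum_x\phi(x)\delta_x$ for $\phi\in M(\mathbb Q^n)$ has the form $F\mapsto\sum_{\mathbf y}(\hat\phi_{\mathbf y}F)(\mathbf y)$. Here $\mathbf y=(y_1,\dots,y_n)$ runs over a lattice in $(H^*)^n$, and $\hat\phi_{\mathbf y}$ is a constant-coefficient differential operator depending periodically on $\mathbf y$. On the first factor of $M(\mathbb Q^n)$ this is the adelic Fourier transform.

The distribution relations and Hecke's theory [14] identify the coinvariants $M_{\mathbb Q^\times}$ with the sum over $k\ge0$ of the Eisenstein series of weight $k+2$ and all levels, tensored with $S^kH^*$. The non-holomorphic series of weight two is included, and $M_0$ gives the holomorphic ones. Hecke's independence theorem says:

(E) An even $\phi\in M$ whose transform is periodic modulo $N$ and supported on integral vectors that are primitive modulo $N$ vanishes in $M_{\mathbb Q^\times}$ only if $\phi=0$.

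The kernel of $(M_0)_{\mathbb Q^\times}\to M_{\mathbb Q^\times}$ is spanned by the classes $[p]$ of $1_{p^{-1}\Lambda}-1_\Lambda$. They also span the $K$-invariants of polynomial degree zero. Hence
$$\mathfrak g_1:=\big((M_0)_{\mathbb Q^\times}\big)^*=\mathfrak e\oplus\mathfrak k ,$$
where $\mathfrak e$ is the annihilator of the $[p]$ and $\mathfrak k$ is the $K$-invariant part of degree zero.

### 2.2 The tower and its depth filtration

A point $\tau$ of the upper half-plane $\mathfrak H$ defines a complex structure on $H_{\mathbb R}$. The curves
$$X_N=(H_{\mathbb R}\setminus N^{-1}\Lambda)/N\Lambda\cong E_\tau\setminus E_\tau[N^2]$$
form a projective system. Their weight-graded fundamental Lie algebras are
$$\mathfrak p_N={\rm Lie}[a,b,t_x\ (x\in N^{-1}\Lambda/N\Lambda)]\big/\big(N^2[a,b]-\textstyle\sum_xt_x\big).$$
Translations and $K$ permute the $t_x$. The group $GL(H)$ acts naturally on $a,b$ and by the determinant on $t_x$. A vector has *type* $(\alpha,\beta)$ if it lies in the $S^{\alpha-\beta}H\otimes\det^\beta$-isotypic part.

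Let $\mathfrak n$ be the ideal generated by the $t_x$, with lower central series $\mathfrak n^m$. It is a free Lie algebra, and $\mathfrak n/\mathfrak n^2$ is free over ${\rm Sym}\,H$ on the $t_x$. We identify $\varprojlim_N\mathfrak n/\mathfrak n^2$ with $M^*$ by sending $e^{{\rm ad}\,u}t_u$ to the evaluation ${\rm ev}_u$. Then $\varprojlim_N{\rm gr}\,\mathfrak n$ is the free Lie algebra $\mathfrak f$ on $M^*$, and $\mathfrak f_n\subset M(\mathbb Q^n)^*$.

For $\psi\in\mathfrak f_n$ define a derivation of $\mathfrak f$ by
$$D_\psi({\rm ev}_u)=[{\rm ev}_u,T_u\psi],\tag{2.1}$$
where $T_u$ is translation by $u\in H$. It determines $\psi$, up to multiples of ${\rm ev}_0$ if $n=1$. Commutators of such derivations are given by the Ihara bracket. In depth one it reads
$$\{\psi,\psi'\}(\phi)=(\psi\otimes\psi'-\psi'\otimes\psi)\big(\phi(u,v)+\phi(v,u+v)-\phi(u+v,v)\big).\tag{2.2}$$

Let $\mathfrak o$ be the Lie algebra of compatible families of outer derivations of the $\mathfrak p_N$ which have negative weight, preserve the conjugacy class of each $t_x$ and commute with translations. Let $\mathfrak o^n$ consist of those with representatives satisfying $D(\mathfrak p_N)\subset\mathfrak n^{n+1}$.

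**Lemma 2.2.1.** *We have $\mathfrak o=\mathfrak o^1$. An element of $\mathfrak o^n$ induces a derivation $D_\psi$ of $\mathfrak f$ with $\psi\in\mathfrak f_n$, called its depth-$n$ term. This embeds ${\rm gr}\,\mathfrak o$ in ${\rm Der}\,\mathfrak f$.*

*Proof.* Choose a representative $D$ commuting with translations. Then $D(t_x)\equiv[t_x,v]$ modulo $\mathfrak n^2$ with $v\in H$ independent of $x$, and an inner derivation removes $v$.

Suppose now that $D(H)\subset\mathfrak n^m$ and $D(t_x)\in\mathfrak n^{m+1}$ for all $x$. The defining relation gives $[Da,b]+[a,Db]\in\mathfrak n^{m+1}$. Since $a,b$ is a regular sequence on ${\rm gr}^m\mathfrak n$, an inner derivation moves $D(H)$ into $\mathfrak n^{m+1}$. This proves the first assertion and the injectivity.

Two representatives as in the definition of $\mathfrak o^n$ differ by an element of ${\rm ad}\,\mathfrak n^{n+1}$, so the induced derivation is well defined. It commutes with $H$ and with translations, hence has the form (2.1). ∎

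The space $\mathfrak f_n$ only contains types with $\beta\ge n$, and $\mathfrak f_1$ only types with $\beta=1$. So an element of $\mathfrak o$ of type $(\alpha,1)$ is determined by its depth-one term, and one of type $(w,w)$ with $w\ge2$ lies in $\mathfrak o^2$.

### 2.3 Eisenstein variations

The Eisenstein variations on the curves $\Gamma(N)\backslash\mathfrak H$ form, in the limit over $N$, a Tannakian category. For the fibre functor ${\rm gr}^W$ its group is $GL(H)\ltimes\exp\mathfrak h$ with $\mathfrak h$ pronilpotent. Let $\mathfrak v\subset\mathfrak h$ be the kernel of the action on constant variations.

We recall two facts from Hain [15]. The monodromy is Zariski dense in $SL(H)\ltimes\exp\mathfrak v$. The resulting injection
$${\rm Hom}_{SL(H)}(\mathfrak v^{\rm ab},S^kH)\hookrightarrow\varinjlim_NH^1(\Gamma(N),S^kH)\tag{2.3}$$
is a morphism of mixed Hodge structures. Its source is of Tate type, so its image meets the cuspidal cohomology trivially and injects into the boundary cohomology. Thus $\mathfrak v$ is generated by vectors of types $(k+1,1)$.

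The fundamental groups and path torsors of $X_N$ at torsion base points give a homomorphism $\mathfrak h\to\mathfrak o$, defined over $\mathbb Q$. Its image commutes with the maps of the tower induced by scalars, so its depth-one terms lie in $\mathfrak g_1$. We let $\mathfrak u_\infty$ be the image of $\mathfrak v$.

Deligne's bigrading gives functorial splittings $s_\tau:{\rm gr}^W\mathbb V_\tau\to\mathbb V_\tau$ which respect the Hodge filtration and tensor products. In this gauge the connection is $d+\Omega$, where $\Omega$ takes values in $\mathfrak v$. Since $F^0\mathfrak v=0$, Griffiths transversality shows that $\Omega$ is a $(1,0)$-form with values in the generators of $\mathfrak v$.

Put $J=s^{-1}\bar s$ and $L=\log J\in\mathfrak h$. This is a version of Brown's series of equivariant iterated Eisenstein integrals [16]. It satisfies $dJ=J\bar\Omega-\Omega J$, hence
$$dL=\bar\Omega-\Omega+\tfrac12[L,\Omega+\bar\Omega]+\ldots\tag{2.4}$$
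The omitted terms involve ${\rm ad}_L^m\Omega$ and ${\rm ad}_L^m\bar\Omega$ with $m\ge2$. In particular $L$ is constant modulo $\mathfrak v$.

Each $g\in GL_2^+(\mathbb Q)$ identifies the towers over $\tau$ and $g\tau$, so $L(g\tau)=gL(\tau)$ in $\mathfrak o$. On the terms in $\mathfrak f_n$, the element $g$ acts by change of variables in $H^n$. The reflection $\iota={\rm diag}(-1,1)$ is antiholomorphic and exchanges $s$ and $\bar s$. Acting diagonally through $GL(H)\times K$, it gives
$$\iota L(-\bar\tau)=-L(\tau)\quad\text{in }\mathfrak o.\tag{2.5}$$

## 3 Relations among depth-graded derivations

In this section we show that derivations of depths one and two satisfy no relations beyond those visible in depth two.

### 3.1 An algebra attached to the groups $GL_n(\mathbb Q)$

Let $X$ be a functor on finite-dimensional rational vector spaces, contravariant for injections. Let $\mathbf A_X(V)$ be spanned by symbols
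$$[\ell_1,\dots,\ell_k]\otimes\phi,\qquad \phi\in X(\ell_1+\dots+\ell_k),\quad k\ge0,$$
alternating in the lines $\ell_i\subset V$, of cohomological degree $2\dim V-k$. The differential is the alternating sum of the operations of omitting a line and restricting $\phi$. Taking group homology chains, put
$$A_X=\bigoplus_{n\ge0}C_*\big(GL_n(\mathbb Q),\mathbf A_X(\mathbb Q^n)\big).$$
We call $n$ the rank.

**Theorem 3.1.1.** *The complex $A_M$ is acyclic in every rank $n\ge3$.*

The proof is given in section 4.

We use four functors satisfying $X(V\oplus V')=X(V)\otimes X(V')$: the constant functor $\mathbb C$, the functor $M$, the functor $\mathcal F$ of finitely supported functions on $V$, and $M\otimes\mathcal F$. For these, direct sum makes $A_X$ an $E_\infty$-algebra. In characteristic zero we may treat it as a commutative differential graded algebra.

Let $R$ be the subalgebra with $k=0$, and let $\bar A_X$ be the quotient of $A_X$ by the symbols whose lines do not span $V$. The spanning symbols resolve the Steinberg module ${\rm St}(V)$. So $\bar A_X$ computes the homology of $GL_n(\mathbb Q)$ with coefficients in ${\rm St}\otimes X$, placed in degree $n$.

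**Lemma 3.1.2.** *We have $A_X\otimes^{\mathbb L}_R\mathbb C\simeq\bar A_X$. Moreover*
$$A_{M\otimes\mathcal F}\otimes^{\mathbb L}_{A_M}\mathbb C\ \simeq\ \bar A_{M\otimes\mathcal F}\otimes^{\mathbb L}_{\bar A_M}\mathbb C\ \simeq\ \mathbb C\oplus M[-1],$$
*with $M$ in rank one.*

*Proof.* Filter $A_X$ by the dimension of $U=\sum\ell_i$. A graded piece computes the homology of the stabilizer of $U$ with coefficients in ${\rm St}(U)\otimes X(U)$. The scalar $2\in GL(V/U)$ acts by $2^{-q}$ on the $q$-th homology of the unipotent radical, so only $q=0$ contributes. The associated graded is therefore the free $R$-module on $\bar A_X$.

For $h\ne0$, multiplication by $[h]$ gives the standard isomorphism
$$\bigoplus_{V=\mathbb Qh\oplus U}{\rm St}(U)\cong{\rm St}(V).\tag{3.1}$$
Thus ${\rm St}\otimes\mathcal F$ is a free module over the monoid ${\rm St}$, generated by $1$ and the rank-one elements $[h]\otimes\delta_h$. Tensoring with $M$ and taking homology gives the second assertion. ∎

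### 3.2 The dual Lie algebra

We use Koszul duality in the following form [17]. A commutative algebra $B$ graded by rank, with $B_0=\mathbb C$, has derived indecomposables $Q(B)$. It has a dual differential graded Lie algebra $\mathfrak g(B)$ with $H^i\mathfrak g(B)=(H^{1-i}Q(B))^*$. This Lie algebra has a minimal model, free on the duals of the positive-rank parts of $H^j(B)$, placed in degree $1-j$. The quadratic part of its differential is dual to the product. Homotopy pushouts of algebras give homotopy pullbacks of Lie algebras.

Put $\mathfrak g=H^0\mathfrak g(A_M)$ and $\bar{\mathfrak g}=H^0\mathfrak g(\bar A_M)$. Their rank-one parts are $\mathfrak g_1$ and $(M_{\mathbb Q^\times})^*$. By Lemma 3.1.2 there is a fibre sequence
$$\mathfrak g(\bar A_M)\to\mathfrak g(A_M)\to\mathfrak g(R).\tag{3.2}$$
In particular the image of $\bar{\mathfrak g}$ is an ideal of $\mathfrak g$, with rank-one part $\mathfrak e$.

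The maps $\mathbb C\to\mathcal F\to\mathbb C$ given by $\delta_0$ and by evaluation at $0$ make $\mathfrak g(A_{M\otimes\mathcal F})$ a split extension of $\mathfrak g(A_M)$. Its kernel is $\mathfrak f$, by the lemma. We obtain an action $\rho:\mathfrak g\to{\rm Der}\,\mathfrak f$, and by composition an action of $\bar{\mathfrak g}$.

Let $h=e_1+e_2$, and consider the triangle
$$\triangle=[e_1]\wedge[h]+[h]\wedge[e_2]+[e_2]\wedge[e_1]\in\Lambda^2\mathbb C[\mathbb P^1(\mathbb Q)].$$
Let $\mathcal I$ be its annihilator in the group ring of $GL_2(\mathbb Q)$. We call $\Psi\in M(\mathbb Q^2)^*$ a *cocycle* if $\mathcal I\Psi=0$.

**Proposition 3.2.1.**

*(i) $H^i\mathfrak g(A_M)=0$ for $i<0$.*

*(ii) There is an injection $\psi:\bar{\mathfrak g}\to\mathfrak f$ with $\rho(\xi)=D_{\psi(\xi)}$. Its image in rank two is the space of cocycles. The map $\rho$ is injective on the image of $\bar{\mathfrak g}$ in $\mathfrak g$.*

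*(iii) $\rho(\xi)=D_\xi$ for $\xi\in\mathfrak g_1$.*

*Proof.* (i) Let ${\rm St}^\infty[-1]$ denote the derived indecomposables of the monoid ${\rm St}$. Tensoring with $X$ and taking homology preserve direct-sum products and homotopy colimits. Hence
$$Q(\bar A_X)_n=C_*(GL_n(\mathbb Q),{\rm St}^\infty\otimes X)[-1].$$
Write $\mathcal F=\mathbb C\delta_0\oplus\mathcal F^\times$. By (3.1), ${\rm St}^\infty\otimes\mathcal F^\times$ is the cofree Lie coalgebra on $\mathcal F^\times(\mathbb Q)$. So ${\rm St}^\infty$ is concentrated in degree zero.

The algebra $A_{\mathbb C}$ is acyclic in positive rank, because $\mathbf A_{\mathbb C}(V)$ is the augmented chain complex of a simplex. By Lemma 3.1.2, $Q(A_M)$ is therefore the fibre of the map $Q(\bar A_M)\to Q(\bar A_{\mathbb C})$ induced by ${\rm ev}_0$. This fibre is $C_*(GL_n(\mathbb Q),{\rm St}^\infty\otimes M_0(\mathbb Q^n))[-1]$, which lies in degrees $\le1$.

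(ii) The extension of $\bar{\mathfrak g}$ by $\mathfrak f$ has the section $s$ used above. It has a second section $s'$, induced by summation $\mathcal F(V)\to\mathbb C$, since $\bar A$ does not involve restriction maps. Put $\psi=s'-s$. This map is dual to the map on coinvariants induced by the surjection
$${\rm St}^\infty\otimes M\otimes\mathcal F^\times\to{\rm St}^\infty\otimes M,$$
so it is injective.

In rank one, $\psi$ is the inclusion into $M^*$. In rank two, ${\rm St}^\infty$ is the kernel of $\Lambda^2\mathbb C[\mathbb P^1(\mathbb Q)]\to{\rm St}$, which is generated by $\triangle$. The element $\triangle\otimes\delta_h$ corresponds to $\pm[e_1]\delta_{e_1}\wedge[e_2]\delta_{e_2}$ in the cofree Lie coalgebra. So $\psi$ is evaluation on $\pm\triangle$, and its image is as stated.

The element $\varepsilon={\rm ev}_0\in\bar{\mathfrak g}_1$ maps to zero in $\mathfrak g$. It thus lies in the image of the connecting map of (3.2), and so is central. The same argument for $M\otimes\mathcal F$ shows that $s\varepsilon$ is central. Therefore
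$$0=[s'\xi,s'\varepsilon]=\rho(\xi){\rm ev}_0+[\psi(\xi),{\rm ev}_0].$$
For $u\in H$, the automorphism $\phi(x)\otimes\delta_v\mapsto\phi(x-v\otimes u)\otimes\delta_v$ of $M\otimes\mathcal F$ commutes with the maps from and to $M$. Hence $\rho(\xi)$ commutes with translations, and $\rho(\xi)=D_{\psi(\xi)}$. The kernel of $\rho$ on $\bar{\mathfrak g}$ is thus $\mathbb C\varepsilon$, which vanishes in $\mathfrak g$.

(iii) The action is dual, up to sign, to the product $\Lambda^2M\to\mathfrak g_1^*\otimes M$ in the cohomology of $A_{M\otimes\mathcal F}$. This product sends $\phi$ to the cycle $[e_1,e_2]\otimes\phi\delta_h$, which is homologous to $([e_1,h]-[e_2,h])\otimes\phi\delta_h$. Averaging over the interchange of $e_1$ and $e_2$ gives the cycle
$$[e_1,h]\otimes\big(\phi(x_1,x_2)-\phi(x_2,x_1)\big)\delta_h .$$
In the basis $(e_1,h)$ its coefficient is $\phi(u+v,u)-\phi(u,u+v)$, which vanishes at $v=0$. This gives (2.1) up to a universal sign, and (ii) fixes the sign. ∎

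### 3.3 The presentation

The Ihara bracket (2.2) is well defined on $\mathfrak g_1\subset M^*/\mathbb C\,{\rm ev}_0$, and ${\rm Rel}$ denotes its kernel. For $\xi\in\Lambda^2\mathfrak g_1^*$ we write $\bar\xi$ for the class of $[e_1,e_2]\otimes\xi$ in $({\rm St}\otimes M(\mathbb Q^2))_{GL_2(\mathbb Q)}$.

**Theorem 3.3.1.** *Let $Z\ne0$ be a closed space of cocycles with $Z\cap\{\mathfrak g_1,\mathfrak g_1\}=0$. Put $\mathfrak q={\rm Lie}[\mathfrak g_1\oplus Z]/({\rm Rel})$.*

*(i) The map $\mathfrak q\to{\rm Der}\,\mathfrak f$ is injective, and $H^i(\mathfrak q)=0$ for $i\ge3$.*

*(ii) ${\rm Rel}\subset\mathfrak g_1\wedge\mathfrak e$.*

*(iii) If $\bar\xi=0$, then $\xi$ annihilates ${\rm Rel}\cap\Lambda^2\mathfrak e$.*

*Proof.* (i) Using Proposition 3.2.1 (ii), regard $Z$ as a subspace of $\mathfrak g_2$. For the moment define ${\rm Rel}$ and $\mathfrak q$ by the kernel of $\Lambda^2\mathfrak g_1\to\mathfrak g_2$. The injectivity proved below shows that the two definitions agree.

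Let $\mathfrak m$ be the minimal model of $\mathfrak g(A_M)$. By Theorem 3.1.1, its generators have ranks one and two. By Proposition 3.2.1 (i), those of negative degree have rank two and degree $-1$, and the differential maps them isomorphically onto ${\rm Rel}$. We may include closed representatives of $Z$ among the generators.

Let $\mathfrak m'$ be generated by $\mathfrak g_1$, $Z$ and the generators of degree $-1$. It is stable under the differential, and $H^0(\mathfrak m')=\mathfrak q$. The remaining generators span a space $C$ in degrees $\ge0$.

Filter $\mathfrak m/\mathfrak m'$ by the number of rank-two generators from $C$. The differential of such a generator lowers this number. So the associated graded is the free Lie algebra on the complex $U\mathfrak m'\otimes C$. In rank $n$ it involves $\mathfrak m'$ only in ranks below $n$.

Suppose that $\mathfrak m'$ has no negative cohomology in those ranks. Then $\mathfrak m/\mathfrak m'$ has none in rank $n$. Hence $H^i(\mathfrak m')\to H^i(\mathfrak m)$ is injective in rank $n$ for $i\le0$. By induction, $\mathfrak m'$ is a free resolution of $\mathfrak q$, and $\mathfrak q\subset\mathfrak g$. The resolution gives the cohomological statement.

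The ideal of $\mathfrak q$ generated by $Z$ lies in the image of $\bar{\mathfrak g}$, so it meets $\ker\rho$ trivially. Thus $\ker\rho\cap\mathfrak q$ commutes with $Z$. A non-zero $z\in Z$ generates a free factor of $\mathfrak q$, so its centralizer is $\mathbb Cz$. As $\rho(z)\neq0$, the map $\rho$ is injective on $\mathfrak q$.

(ii) We must show that $[p]\cdot[q]=0$ in $H^2(A_M)$. The classes $[p]$ come from $H_1(\mathbb Q^\times)\subset H^1(R)$, so the product comes from $H_2(GL_2(\mathbb Q),\mathbb C)$. Since $K_2(\mathbb Q)$ is torsion, this group is the image of $H_2(GL_1(\mathbb Q),\mathbb C)$. It therefore consists of multiples of the empty symbol of rank one. That symbol is the boundary of $[e_1]\otimes1_\Lambda$.

(iii) Lift an element of ${\rm Rel}\cap\Lambda^2\mathfrak e$ to $\Lambda^2\bar{\mathfrak g}_1$. Its bracket vanishes, because $\rho$ is injective on $\bar{\mathfrak g}_2$. By the description of minimal models, pairing with this lift factors through $H^2(\bar A_M)$, where $\xi$ becomes $\bar\xi$. ∎

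## 4 Proof of Theorem 3.1.1

In this section $V=\mathbb Q^n$ with $n\ge3$, and $G=GL_n$. We express the cohomology in question by automorphic forms on Levi subgroups, and then cancel the terms in pairs.

### 4.1 Reduction to parabolic subgroups

The functor ${\rm Pol}(V\otimes H)$ is a sum of Schur functors $S_\lambda V^*$ with $\lambda=(\lambda_1,\lambda_2)$. Fix $\lambda$.

Regard elements of $V\otimes H\otimes\mathbb A_f$ as matrices. Impose the condition rank $\le1$ at one prime after another, and then the condition rank $0$ in the same way. Schwartz functions on a decreasing intersection of closed sets form the direct limit of those on the sets. So it suffices to treat $X(V)=\mathcal S(\mathcal Z)\otimes S_\lambda V^*$ in two cases.

In the first case $\mathcal Z=\{0\}$. If $\lambda=0$ we obtain $A_{\mathbb C}$. Otherwise the scalar $2$ acts by $2^{-|\lambda|}$, and the homology vanishes.

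In the second case, which we now assume, there are $r\in\{1,2\}$ and a prime $p$ as follows. The set $\mathcal Z$ is defined by requiring rank exactly $r$ at $p$, and rank at most some $r_q\le r$ at every other prime $q$.

The span map from sets of lines to non-zero subspaces has contractible fibres in the sense of Quillen. So $\mathbf A_X(V)$ may be replaced by the augmented complex of flags, with coefficients in $X$ of the largest member. Let $P$ be a standard parabolic subgroup, with block sizes $n_1,\dots,n_k$. Let $U$ be the largest proper member of its flag, with $U=0$ if $P=G$. Pairing the flag ending in $U$ with the one ending in $V$ leaves the module
$$X_P=\ker\big(X(V)\to X(U)\big).$$
We obtain a spectral sequence converging to the dual of the cohomology of $A_X$ in rank $n$, with first page
$$E_1=\bigoplus_PH^*(P(\mathbb Q),X_P^*).\tag{4.1}$$
The differential $d_1$ is the signed sum of the restriction maps for splitting one block. We shall show that $E_2=0$.

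### 4.2 Automorphic forms

Put $\nu=|\det|^{-1}$. Induction and Jacquet modules are unnormalized. Suppose that a cuspidal representation $\pi$ of $GL_m$, local or global, occupies a block followed by blocks of total size $m'$. We call $\pi\nu^{m'+(m-1)/2}$ its *label*, and we write cuspidal supports as collections of labels. The trivial representation of $GL_j$ has support
$$\Sigma_j=\{\nu^0,\dots,\nu^{j-1}\},$$
and these labels occur in its constant term in decreasing order. Infinitesimal characters are normalized so that $\nu^e$ has $\{e\}$.

The space $\mathcal A_P$ of automorphic forms on the Levi factor of $P$ decomposes by cuspidal support [18, 19] into summands $\mathcal A(\Pi_1,\dots,\Pi_k)$. Polynomials in the logarithms of the determinants are allowed. We use the same symbols for the representations induced to $G$. Let $\mathbf 1_j\subset\mathcal A(\Sigma_j)$ be the product of the one-dimensional representation with these polynomials.

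Let $Y$ be a smooth $P(\mathbb A_f)$-module tensored with an algebraic representation. Then
$$H^*(P(\mathbb Q),Y^*)={\rm Ext}^*_P(Y,\mathcal A_P).\tag{4.2}$$
Here Ext is taken in smooth modules at the finite places and relative to a maximal compact subgroup at infinity. For modules induced from compact open subgroups, (4.2) is Franke's theorem [20] combined with van Est's theorem for the unipotent radical. The general case follows by resolving $Y$. If $Y$ is a $G$-module, restriction to a smaller parabolic corresponds to the constant term.

For coefficients $S_\lambda V^*$, Wigner's lemma leaves only supports with infinitesimal character
$$I=\{0,1,\dots,n-3,\ \lambda_2+n-2,\ \lambda_1+n-1\}.$$
There are finitely many at each level, so (4.2) is the product of their contributions. Each label $\pi$ accounts for a subset of $I$, whose mean we call $\mu(\pi)$. The representation $\pi\nu^{-\mu(\pi)}$ is unitary.

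The next lemma is a special case of the idea behind Franke's filtration.

**Lemma 4.2.1.** *Let $\Pi\ni\nu^0$ be a cuspidal support of $GL_m$ whose infinitesimal character consists of distinct non-negative integers. For $\Sigma_j\subset\Pi$ let*
$$c_j:\mathcal A(\Pi)\to\mathcal A(\Sigma_j,\Pi\setminus\Sigma_j)$$
*be the component of the constant term, and let $F_j=\ker c_1\cap\dots\cap\ker c_j$. Then the last $F_j$ is zero, and $c_j$ identifies $F_{j-1}/F_j$ with ${\rm Ind}\big(\mathbf 1_j\otimes\mathcal A(\Pi\setminus\Sigma_j)\big)$.*

*Proof.* The cuspidal components of a non-zero $f\in\mathcal A(\Pi)$ are indexed by orderings of $\Pi$. Attach to an ordering the polygon in which a label $\pi$ of $GL_d$ gives an edge of width $d$ and slope $\mu(\pi)$. Among the orderings occurring in $f$, choose one whose lower convex hull is minimal. Among those with this hull, choose one with the most vertices on it. These vertices cut $\Pi$ into $\Pi_1,\dots,\Pi_k$, with weakly increasing means.

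By the two extremal choices, every ordering of $f$ that refines this partition lies strictly above the hull between the chosen vertices. Langlands' criterion [18, I.4.11] shows that the $(\Pi_1,\dots,\Pi_k)$-component of $f$ is square-integrable modulo the centre, up to logarithmic factors.

By the classification of Mœglin and Waldspurger [21], the block containing $\nu^0$ is some $\Sigma_j$, and the corresponding factor lies in $\mathbf 1_j$. All other blocks have mean at least $j$, so this block comes first. Thus either $c_jf\ne0$ for some $j<m$, or $f\in\mathbf 1_m$. This proves that the last $F_j$ vanishes. Applied to $GL_j$, it shows that $c_j(F_{j-1})$ lies in the stated induced representation.

Conversely, let $\varphi$ lie in that representation. Its Eisenstein series $E(\varphi,s)$ is meromorphic, and its cuspidal components are sums over shuffles of those of $\varphi$ [22]. Let $f$ be the constant Laurent coefficient at $s=0$. The labels are distinct, so only the identity shuffle begins with the elements of $\Sigma_j$. Hence $c_jf=\varphi$. In every shuffle $\nu^{j-1}$ precedes the other elements of $\Sigma_j$, so $c_if=0$ for $i<j$. ∎

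### 4.3 A local computation

Fix a prime $q$. Let $I(s,m)$ be the space of Schwartz functions on injective maps $\mathbb Q_q^s\to\mathbb Q_q^m$.

**Lemma 4.3.1.** *The Jacquet module along $P$ of the Schwartz space of matrices of rank $s$ has a finite filtration indexed by decompositions $s=s_1+\dots+s_k$. Its pieces are sums of copies of*
$$\bigotimes_iI(s_i,n_i)\,\nu^{-(s_{i+1}+\dots+s_k)}.$$
*Those with $s_k=0$ come from matrices in $U\otimes H$. Moreover:*

*(i) Put $d_i=\sum_{l\ge i}(n_l-s_l)$. In each irreducible subquotient of such a piece, the $i$-th block contains the labels $\nu^e$ with $d_{i+1}\le e<d_i$.*

*(ii) If $0<s<m$, then ${\rm Ext}^*_{GL_m(\mathbb Q_q)}\big(I(s,m),\mathbb C[\log|\det|]\big)=0$.*

*Proof.* Fibring over the space of kernels shows that the Schwartz space is a sum of copies of $I(s,n)$. Stratify the injective maps by the dimensions of the inverse images of the flag. A stratum fibres over a flag variety of $\mathbb Q_q^s$. Its fibre consists of block triangular matrices with injective diagonal blocks, and the unipotent radical acts transitively on the off-diagonal entries. Integration over these entries gives the stated piece, the twist being the Jacobian.

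The module $I(s,m)$ is parabolically induced from $\mathcal S(GL_s)\otimes1$. This gives (i).

For (ii), the kernel $G^0$ of $|\det|$ acts transitively on injective maps, with stabilizer $GL_{m-s}^0\ltimes\mathbb Q_q^{s(m-s)}$. The higher smooth homology of this stabilizer vanishes, since $GL^0_{m-s}$ acts on its building with compact stabilizers and a simplex as quotient. So $H_*(G^0,I(s,m))$ is a line, detected by Haar measure. The quotient $GL_m/G^0$ acts on it by $|\det|^s\ne1$. On $\mathbb C[\log|\det|]$ it acts locally unipotently. ∎

We shall use (i) as follows. If the local support of an automorphic summand does not occur in a given piece, some element of the Bernstein centre [23] kills the piece and is invertible on the summand. All Ext groups between them then vanish.

### 4.4 Cancellation

Consider the exact sequence of $P$-modules
$$0\to Y'\to X(V)\to Y''\to0,\qquad Y''=\mathcal S\big(\mathcal Z\cap(U\otimes H\otimes\mathbb A_f)\big)\otimes S_\lambda V^* .$$
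The map $Y''\to X(U)$ is an isomorphism on $P(\mathbb Q)$-homology. Indeed, the scalars in $GL(V/U)$ have strictly negative weights on its kernel, and non-positive weights on the homology of the unipotent radical. So we may replace $X_P$ by $Y'$.

*Step 1: the possible supports.* Suppose that $(\Pi_1,\dots,\Pi_k)$, with union $\Pi$, contributes to (4.2) for one of the three modules. By Lemma 4.3.1 (i), $\Pi$ contains $\Sigma:=\Sigma_{n-r}$ locally at every prime.

We claim that it does so globally. Suppose that $\nu^0,\dots,\nu^{e-1}\in\Pi$ and $e<n-r$. At an unramified prime, the exponents of a label $\pi$ differ from $\mu(\pi)$ by less than $\frac12$ [24]. So the label containing $\nu^e$ locally has $\mu(\pi)<e+\frac12$. Its infinitesimal character consists of distinct integers $\ge e$, hence is $\{e\}$. This label is therefore the same Hecke character for all such primes, and it equals $\nu^e$.

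Call the elements of $\Pi\setminus\Sigma$ *extra*. They are characters, or a single cusp form on $GL_2$. The local exponents of a unitary cusp form on $GL_2$ have absolute value at most $\frac12$. So at every prime the exponents of the extra labels are at least $n-r$. Each element of $\Sigma$ thus occurs exactly once locally, in the same block as globally.

Lemma 4.3.1 (i) now shows that the block containing $\nu^e$ moves weakly to the left as $e$ increases from $0$ to $n-r-1$. We call tuples with these properties *admissible*.

*Step 2: the first page.* Call an admissible tuple *closed* if its last block contains no extra label. Then $\Pi_k=\Sigma_{n_k}$ with $n_k\le n-r$.

Only closed tuples contribute for $Y''$, because $GL(V/U)$ acts trivially on its finite part and $Y''=0$ for $n_k>n-r$.

No closed tuple contributes for $Y'$. Indeed, filter $Y'$ by the first prime $q$ at which the matrix lies outside $U\otimes H$. At that prime the Jacquet pieces have $s_k\ge1$. By Lemma 4.3.1 (i), the label $\nu^{n_k-s_k}$ then lies in an earlier block, which is impossible for a closed tuple. Vanishing of Ext passes to the union of this filtration.

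Consequently (4.1) is a product over $\Pi$ of finite complexes. Their terms are the groups ${\rm Ext}^*_G\big(X(V),\mathcal A(\Pi_1,\dots,\Pi_k)\big)$ for the admissible tuples which are not closed. The differential is induced by constant terms.

*Step 3: a matching.* Since $n>r$, the label $\nu^0$ lies in $\Sigma$. Let $\Pi_i$ be its block, so that $\Pi_i\cap\Sigma=\Sigma_m$ for some $m\geq 1$.

If $\Pi_i$ contains an extra label, call the tuple *mixed*, and match it with the tuple obtained by splitting $\Pi_i$ into $(\Sigma_m,\Pi_i\setminus\Sigma_m)$. Every other tuple arises in this way exactly once. Indeed, its block $\Pi_i=\Sigma_m$ is not the last, and the next block consists of extra labels.

Order the matched pairs lexicographically by the values $(k,i)$ of their mixed member. Every component of $d_1$ outside the matching strictly increases this value. It remains to show that the component $c_m$ within a pair induces an isomorphism on Ext.

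Filter $\mathcal A(\Pi_i)$ in the source and $\mathcal A(\Sigma_m)$ in the target by Lemma 4.2.1. On both sides the pieces with $j<m$ have zero Ext, because they put $\nu^0$ to the left of $\nu^{m-1}$. On the pieces with $j=m$, the map $c_m$ is an isomorphism.

Pieces with $j>m$ occur only in the source, and only when $m=n-r$. For these, consider the prime $p$. By Lemma 4.3.1 (i), only one Jacquet piece can contribute. It has full rank on all blocks other than $\Sigma_j$, and rank $j-m$ on $\Sigma_j$. On that block we must compute Ext from $I(j-m,j)$ to $\mathbb C[\log|\det|]$, both twisted by the same character. It vanishes by Lemma 4.3.1 (ii).

Thus $E_2=0$, and Theorem 3.1.1 follows. ∎

## 5 Periods in depths one and two

In this section we construct the generators of $\mathfrak l$ and prove the regulator statement needed to lift ${\rm Rel}$. We write $|y|$ for the norm on $H^*_{\mathbb R}$ in the conformal class $\tau$ for which $\Lambda^*$ has covolume one. Conditionally convergent sums are treated in appendix A.

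### 5.1 The first terms of $L(\tau)$

Let $\mathcal E(\tau)\in\mathfrak g_1$ be the depth-one term of $L(\tau)$. For $w\ge2$ let $\Psi_w(\tau)$ be the depth-two term of its component of type $(w,w)$. It pairs with the functions whose polynomial factor is $\det^{w-2}$.

Call $\phi\in M_0(\mathbb Q^2)$ *generic* if, for some prime $\ell$, the support of $\hat\phi$ lies in a compact subset of $GL_2(\mathbb Q_\ell)$. Put
$$F(\mathbf y)=\frac{\det\mathbf y}{|y_1|^2\,|y_2|^2\,|y_1+y_2|^2}.$$
The first formula below is the classical period of the elliptic polylogarithm [25]. The second has the shape of a Hodge correlator [26].

**Proposition 5.1.1.** *There are non-zero constants $c_1,c_2$ such that, for $\phi\in M_0$ and for generic $\phi$ with polynomial factor $\det^{w-2}$ respectively,*
$$\mathcal E(\phi)=c_1\lim_{s\to0^+}\sum_{y\ne0}e^{-s|y|^2}\,\hat\phi_y|y|^{-2},\qquad \Psi_w(\phi)=c_2\lim_{s\to0^+}\sum_{\mathbf y}|\det\mathbf y|^{-s}\,\hat\phi_{\mathbf y}F(\mathbf y).\tag{5.1}$$

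*Proof.* Fix $\tau$ and a sufficiently divisible $N$, and let the base point $z$ vary in $X_N$. In Deligne's gauge the connection on $\mathfrak p_N$ is $d+{\rm ad}(\omega_0+\theta)$, the smooth form of the KZB connection [8, 27]. Here $\omega_0$ is the tautological $H$-valued form. The form $\theta$ has type $(1,0)$ and is linear in the $t_x$. Near $x$ it equals $\pm t_x\,dz/2\pi i(z-x)$ up to a bounded form.

Let $D$ represent $L(\tau)$, commute with translations and map $\mathfrak p_N$ into $\mathfrak n^2$. At $z$, the derivation $\log(s^{-1}\bar s)$ is $D+{\rm ad}\,\gamma(z)$. It lowers weights by at least two, so $\gamma(z)\in\mathfrak n$. With $\nabla=d+{\rm ad}\,\omega_0$, the analogue of (2.4) is
$$\nabla\gamma-D\omega_0\equiv\bar\theta-\theta+\tfrac12D(\theta+\bar\theta)+\tfrac12[\gamma,\theta+\bar\theta]\pmod{\mathfrak n^3}.\tag{5.2}$$
The function $\gamma$ grows at most like a power of a logarithm at the punctures, so (5.2) holds for currents.

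The logarithm of the local monodromy at $0$ is real and tends to $\pm t_0$ in both gauges. Hence $Dt_0=\lim_{z\to0}[t_0,\gamma(z)]$. The terms we want can therefore be read off from $\gamma(0)$.

In depth one, (5.2) says $\nabla\gamma_1=\bar\theta-\theta$. So $\theta+\bar\theta$ is a constant multiple of $*\nabla\gamma_1$. By flatness, $\nabla{*}\nabla\gamma_1$ is a constant multiple of $\sum\delta_xt_x$ minus its mean. On the Fourier mode $y$, the operator $\nabla$ is multiplication by $2\pi i(y+v)$, where $v={\rm ad}\,\omega_0/2\pi i$. Thus $\gamma_1$ is proportional to
$$\sum_{y\ne0}\sum_xe^{2\pi iy(z-x)}\,|y+v|^{-2}\,t_x .$$
Pairing with $\phi$ at $z=0$ gives the first formula.

For depth two, project (5.2) to $\mathfrak p_N/([a,b])$, which is graded by depth. If $\phi$ is generic, then $y_1$, $y_2$ and $y_1+y_2$ are non-trivial characters of $N^{-1}\Lambda/N\Lambda$ on the support of $\hat\phi$. So $\phi$ is defined on this quotient and kills translation-invariant elements. In particular it kills $D\omega_0$, as well as the inner correction in Lemma 2.2.1.

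Apply $\nabla*$ to the depth-two part of (5.2). The term containing $D(\theta+\bar\theta)$ becomes a multiple of $\nabla^2D\gamma_1=0$. Hence $\nabla{*}\nabla\gamma_2$ is a non-zero multiple of $[\nabla\gamma_1,\nabla\gamma_1]$.

The singular part $t_x\log|z-x|$ of $\gamma_1$ commutes with itself. So this bracket is $O\big(|z-x|^{-1}\,|\log|z-x||\big)$, uniformly under heat-kernel smoothing of $\gamma_1$. We may therefore invert $\nabla{*}\nabla$ mode by mode. This gives the second formula with the cutoff $e^{-s|y_1|^2-s|y_2|^2}$, and Lemma A.1 changes the cutoff. ∎

### 5.2 The generators

By (2.4) and (5.1), the depth-one term of $\Omega$ pairs with $\phi\in M_0$ to give the holomorphic Eisenstein series $-\partial\mathcal E(\phi)$. These series give all Eisenstein classes. In view of (2.3), the depth-one term is an isomorphism $\mathfrak v^{\rm ab}\to\mathfrak e$. We use it to identify $\mathfrak e$ with the part of $\mathfrak v$ of types $(\alpha,1)$.

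For $\phi=[p]$, the pole of the Epstein zeta function shows that $\mathcal E(\phi)$ is a fixed non-zero multiple of $\log p$. These logarithms are linearly independent over $\mathbb Q$, and $\mathfrak h\to\mathfrak g_1$ is defined over $\mathbb Q$. So the $[p]$ are independent, and this map is surjective. We let $\kappa_p\in\mathfrak o$ be the element of type $(1,1)$ whose depth-one term is the element of $\mathfrak k$ dual to $[p]$.

**Definition 5.2.1.** For $w\ge2$ and a character $\chi$ of $\widehat{\mathbb Z}^\times$, let $z_{w,\chi}\in\mathfrak o$ be the component of $L(i)$ which has type $(w,w)$ and on which $K$ acts by $\chi\circ\det$.

By (2.5) it vanishes unless $\chi(-1)=(-1)^{w-1}$.

**Proposition 5.2.2.** *If $\chi(-1)=(-1)^{w-1}$, the depth-two term $\Psi_{w,\chi}$ of $z_{w,\chi}$ is a cocycle and does not lie in $\{\mathfrak g_1,\mathfrak g_1\}$.*

*Proof.* Consider the triangle inscribed in the unit circle with vertices $e^{2i\arg y}$, for $y=y_1,\ y_1+y_2,\ y_2$. Its signed area is $2\det(\mathbf y)^2F(\mathbf y)$. Signed area is a sum over oriented edges. So $\mathcal I$ annihilates the density $F\,d\mathbf y$. By (5.1), $\varrho\Psi_w(\tau)$ vanishes on generic functions for every $\varrho\in\mathcal I$.

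The differences $\Psi_w(\tau)-\Psi_w(\tau')$ lie in $\{\mathfrak e,\mathfrak e\}$, which consists of cocycles by Proposition 3.2.1. So $\varrho\Psi_w(\tau)$ is independent of $\tau$, and is therefore invariant under $GL_2^+(\mathbb Q)$ acting on $H$. By strong approximation, $\varrho\Psi_{w,\chi}$ is an eigendistribution for $GL_2(\mathbb A_f)$.

Up to a character of finite order, its Fourier transform scales like $|\det\mathbf y|^w\,d^\times\mathbf y$. At a prime $\ell$ it is supported on singular matrices. The singular orbits are $\{0\}$ and copies of $\mathbb Q_\ell^2\setminus\{0\}$. Their eigendistributions have exponents $0$ and $1$. Since $w\ge2$, we get $\varrho\Psi_{w,\chi}=0$.

For the second claim, the Farey triangles tile the disc, and each arises from six elements of $SL_2(\mathbb Z)$. This gives Hurwitz's identity [28]
$$\sum_{g\in SL_2(\mathbb Z)}F(\mathbf yg)=3\pi\,{\rm sgn}(\det\mathbf y)\det(\mathbf y)^{-2}.$$
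Let $\eta$ be a Dirichlet character of modulus greater than one with $\eta(-1)=(-1)^{w-1}$. Define a generic $\phi$ by $\hat\phi_{\mathbf y}=\eta(\det\mathbf y)\det(\partial)^{w-2}$ for integral $\mathbf y$. Cayley's identity says $\det(\partial)\det^s=s(s+1)\det^{s-1}$. There are $\sum_{e\mid d}e$ sublattices of index $d$. Hence
$$\Psi_w(\phi)=6\pi c_2\,(w-2)!\,(w-1)!\;L(\eta,w)\,L(\eta,w-1)\ne0 .$$
Choose $\eta$ so that $\phi$ pairs with the $\chi$-component.

We have $\phi\circ g=\det(g)\phi$ for $g\in GL_2(\mathbb Z)$ acting on $\mathbb Q^2$. So each of the three functions in (2.2) is odd in $u$. The elements of $\mathfrak g_1$ are even functionals, and therefore $\phi$ annihilates $\{\mathfrak g_1,\mathfrak g_1\}$. ∎

The $\Psi_{w,\chi}$ belong to distinct characters of $GL(H)\times K$. So their span $Z$ satisfies the hypothesis of Theorem 3.3.1.

### 5.3 The regulator

Let $S=S_\lambda H$. In this subsection test functions take values in $S$, and their polynomial factors are $GL(H)$-equivariant. Such an element $\xi\in\Lambda^2\mathfrak g_1^*\otimes S$ defines a closed $S$-valued form
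$$r(\xi)=\xi(k\mathcal E,k\,d^c\mathcal E)\quad\text{on}\quad\mathcal Y_N=SL_2(\mathbb Z)\backslash\big(\mathfrak H\times GL_2(\mathbb Z/N)\big),$$
where $k$ is the second coordinate and $N$ is sufficiently divisible.

This is Beilinson's regulator of a cup product of Eisenstein classes. Its non-vanishing on cusp forms goes back to [29], see also [6, 30]. Modular symbols with values in such products appear in [9, 31], and a related theta kernel appears in [32]. We need an injectivity statement, which we prove directly.

Call $\phi\in M(\mathbb Q^2)$ a *Manin function* of level $N\ge3$ if it is antisymmetric and even in each variable, and $\hat\phi$ is periodic modulo $N$ and supported on integral matrices invertible modulo $N$.

**Lemma 5.3.1.** *For each $\xi$ there is a Manin function $\phi\in\Lambda^2M_0\otimes S$ with $\bar\phi=\bar\xi$.*

*Proof.* Choose a representative of $\xi$, and a finite non-empty set $T$ of primes outside which its transform is the characteristic function of the integral matrices.

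At $q\in T$, the group $GL_2(\mathbb Q_q)$ acts on Fourier transforms by $|\det g|^2\hat\phi(\mathbf yg)$. On a singular stratum, a line in the kernel of $\mathbf y$ therefore contributes the label $\nu^{-1}$. An automorphic support with infinitesimal character $\{\lambda_2,\lambda_1+1\}$ has only non-negative local exponents.

Apply (4.2) to $GL_2$ and to its Borel subgroup, after inducing the coefficients from $GL_2(\mathbb Z[1/T])$. It follows that the singular strata, tensored with ${\rm St}$, have no homology under $GL_2(\mathbb Z[1/T])$.

So we may assume that the transform is supported on $\prod_{q\in T}GL_2(\mathbb Q_q)$, and then on $\prod_{q\in T}GL_2(\mathbb Z_q)$. The module ${\rm St}$ is generated by $[e_1,e_2]$ under $GL_2(\mathbb Z)$. Averaging over signed permutations gives a Manin function $\phi$.

The map $[\ell,\ell']\otimes\phi\mapsto\phi|_{\ell'}-\phi|_\ell\in M_{\mathbb Q^\times}$ is well defined on coinvariants and kills $\bar\xi$. So $\phi(0,\cdot)$ vanishes in $M_{\mathbb Q^\times}$. By (E), it is zero. ∎

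Call a cohomology class *elementary* if it is zero, or if $\lambda_2=0$ and it is the class of $(k\,d^c\mathcal E)(\phi')$ for some $\phi'\in M_0\otimes S$.

**Proposition 5.3.2.** *If $\phi\in\Lambda^2M_0\otimes S$ is a Manin function and the class of $r(\phi)$ is elementary, then $\bar\phi=0$.*

*Proof.* Put $h_i=|y_i|^{-2}$. Let $\vartheta\in(-\frac\pi2,\frac\pi2]$ be the oriented angle between the lines of $y_1$ and $y_2$. For the standard basis, $h_1$ and $h_2$ are ${\rm Im}\,\tau$ and ${\rm Im}(-1/\tau)$. A calculation in polar coordinates gives, up to a constant,
$$h_1d^ch_2-h_2d^ch_1=dB,\qquad B=\det(\mathbf y)^{-2}(\vartheta-\sin\vartheta\cos\vartheta).$$
The function $B$ is homogeneous of degree $-2$ in each $y_i$. It is smooth, also across $\det\mathbf y=0$, apart from a jump of $\pi\det(\mathbf y)^{-2}$ along the geodesic $C_{\mathbf y}\subset\mathfrak H$ where $y_1\perp y_2$.

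Apply $|\det\mathbf y|^{-s}\hat\phi_{\mathbf y}$ and sum over $\mathbf y$, doing the same for the $K$-translates of $\phi$. For $s>0$ all sums converge absolutely, and by Lemma A.1 the left side tends to a non-zero multiple of $r(\phi)$ as $s\to0$. So the class of $r(\phi)$ is a non-zero multiple of the limit of the classes of the currents
$$\sum_{\mathbf y}|\det\mathbf y|^{-s}\,(\hat\phi_{\mathbf y}{\det}^{-2})(\mathbf y)\,\delta_{C_{\mathbf y}}.\tag{5.3}$$

Let $m(\phi)\in H^1(\mathcal Y_N,S)$ be the contribution of $\det\mathbf y=1$. By the symmetries of $\phi$, that of $\det\mathbf y=-1$ is the same. Cauchy's identity
$$\det(1-A)^{-2}=\sum_\lambda(\lambda_1-\lambda_2+1)\,{\rm tr}\,S_\lambda(A)$$
has no zero coefficient. So applying an equivariant operator to $\det^{-2}$ at the identity identifies these operators with $S$, compatibly with $SL_2(\mathbb Z)$. Under this identification, $m(\phi)$ is the Poincaré dual of the Manin symbol $[e_1,e_2]\otimes\phi$. If it vanishes, this symbol is already zero in the $SL_2(\mathbb Z)$-coinvariants. It suffices to prove that $m(\phi)=0$.

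Group the terms of (5.3) by the sublattice spanned by $y_1,y_2$. For $s=0$ they are homogeneous of degree $-4-|\lambda|$. The class of (5.3) is therefore
$$2\mathcal L(s)\,m(\phi),\qquad\mathcal L(s)=\sum_{(d,N)=1}d^{-\lambda_1-2-s}\,T_d ,$$
where the $T_d$ are the classical Hecke operators in weight $\lambda_1-\lambda_2+2$. They act semisimply.

On a cuspidal eigenspace, $\mathcal L(0)$ is an absolutely convergent Euler product. On an Eisenstein eigenspace, $\mathcal L(s)$ is a product $L(\eta_1,\lambda_2+1+s)L(\eta_2,\lambda_1+2+s)$. So $H^1(\mathcal Y_N,S)$ is the sum of a regular part, on which $\mathcal L(0)$ is invertible, and a polar part, on which every eigenvalue has a pole. Since the limit exists, $m(\phi)$ is regular.

Elementary classes lie in the polar part. After averaging we may take $\phi'$ of level $N$. The corresponding form is a sum over single vectors $y$, and in this case $\mathcal L(s)$ weights a sublattice by its index to the power $-1-s$. For $y$ of divisibility $e$ we have
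$$\sum_{\Lambda'\ni y}[\Lambda^*:\Lambda']^{-1-s}=\zeta(1+s)\sum_{e'\mid e}e'^{-s}.$$
After removing the Euler factors at $N$, the eigenvalues on these forms are thus $\zeta(1+s)L(\eta,\lambda_1+2+s)$, which have poles.

So $\mathcal L(0)m(\phi)$ is both regular and polar, and $m(\phi)=0$. ∎

## 6 Proof of Theorems 1.1.1 and 1.2.1

We prove both theorems together. Fix an Eisenstein variation $\mathbb V$ on $\mathcal M_{1,1}$, possibly zero.

### 6.1 Adjoining the variation

Put $\mathfrak o'=\mathfrak o\times W_{-1}{\rm End}({\rm gr}^W\mathbb V)$, with $K$ acting trivially on the second factor. Let $\mathfrak u'$ be the image of $\mathfrak v$ in $\mathfrak o'$. Our aim is to show that $\mathfrak u'\to\mathfrak u_\infty$ is injective.

The map $\mathfrak e\to\mathfrak u'$ is $K$-equivariant. On the first factor this follows from Lemma 2.2.1. On the second it holds because the connection form of $\mathbb V$ involves only Eisenstein series of level one. So $\mathfrak u'$ is stable under $GL(H)\times K$.

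Now regard $L(\tau)$ as an element of $\mathfrak o'$, and define $z_{w,\chi}\in\mathfrak o'$ as before. Modulo $\mathfrak u'$, the element $L(\tau)$ is constant and invariant under $SL(H)$. It is also invariant under the diagonal action of $SL_2(\mathbb Z)$, hence under $SL_2(\widehat{\mathbb Z})$. Thus
$$L(\tau)=\gamma(\tau)+z_1+\sum_{w\ge2,\ \chi}z_{w,\chi},\qquad\gamma(\tau)\in\mathfrak u',\tag{6.1}$$
where $z_1$ is the $SL_2(\widehat{\mathbb Z})$-invariant component of $L(i)$ of type $(1,1)$. All these components normalize $\mathfrak u'$.

The element $z_1$ lies in the image of $\mathfrak h$, and its depth-one term is a non-zero element of $\mathfrak k$. Choose a continuous lift of $\mathfrak k$ to elements of type $(1,1)$ in this image, so that the lift contains $z_1$. Such a lift is automatically $K$-invariant.

**Lemma 6.1.1.** *If $\chi(-1)\ne(-1)^{w-1}$, then $z_{w,\chi}$ centralizes $\mathfrak u'$.*

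*Proof.* Its component in $\mathfrak o$ is zero. By (2.5), the reflection exchanges $\Omega$ and $\bar\Omega$. So on ${\rm gr}^W\mathbb V$ the function $J'(\tau)=\iota J(-\bar\tau)^{-1}\iota$ satisfies the same differential equation and equivariance as $J$.

Then $J'J^{-1}$ is a global flat section of ${\rm End}\,\mathbb V$. By the theorem of the fixed part it lies in a constant subvariation, and so commutes with $\mathfrak v$. Hence $L(i)+\iota L(i)$ centralizes $\mathfrak u'$. So does its isotypic component $2z_{w,\chi}$. ∎

From now on $(w,\chi)$ satisfies $\chi(-1)=(-1)^{w-1}$. Form the abstract semi-direct product
$$\mathfrak l'=\mathfrak u'\rtimes{\rm Lie}[\mathfrak k,z_{w,\chi}],$$
with a free second factor. It carries an action of $GL(H)\times K$ and maps onto $\mathfrak l\subset\mathfrak o$.

Omitting the terms of the other parity from (6.1) defines an $SL_2(\mathbb Z)$-equivariant function $\tilde L(\tau)\in\mathfrak l'$. It satisfies (2.4), because that equation only involves the action of $L$ on $\mathfrak u'$.

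### 6.2 Lifting the relations

The algebra $\mathfrak l'$ is generated by $\mathfrak g_1$ and the $z_{w,\chi}$. Give these degrees one and two, and let $\mathfrak l'^{\,n}$ be the resulting decreasing filtration. It maps into the depth filtration of $\mathfrak o$, and $\mathfrak l'=\mathfrak g_1\oplus\mathfrak l'^{\,2}$. Let ${\rm Rel}'\subset{\rm Rel}$ be the kernel of the bracket $\Lambda^2\mathfrak g_1\to\mathfrak l'^{\,2}/\mathfrak l'^{\,3}$.

**Proposition 6.2.1.** *We have ${\rm Rel}'={\rm Rel}$.*

*Proof.* An element of $[\mathfrak k,\mathfrak e]$ lies in $\mathfrak u'$ and has types $(\alpha,2)$. So it is a quadratic expression in $\mathfrak e$. Together with Theorem 3.3.1 (ii), this gives
$${\rm Rel}={\rm Rel}'+({\rm Rel}\cap\Lambda^2\mathfrak e).$$
It thus suffices to show that an equivariant $S$-valued $\xi$ which annihilates ${\rm Rel}'$ also annihilates ${\rm Rel}\cap\Lambda^2\mathfrak e$.

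For any such $\xi$ the form $r(\xi)$ is exact. Indeed, $\xi=\eta\circ[\ ,\ ]$ for an equivariant linear map $\eta$ on $\mathfrak l'/\mathfrak l'^{\,3}$ that vanishes on $\mathfrak g_1$. By (2.4), $d\,\eta(k\tilde L)$ is a non-zero constant times $r(\xi)$.

Choose $\phi$ as in Lemma 5.3.1. By Theorem 3.3.1 (iii), $\xi-\phi$ annihilates ${\rm Rel}\cap\Lambda^2\mathfrak e$. So
$$\xi-\phi=\xi_1+\xi_2,$$
where $\xi_1$ annihilates ${\rm Rel}$ and $\xi_2$ annihilates $\Lambda^2\mathfrak e$. The form $r(\xi_1)$ is exact by the previous paragraph. The element $\xi_2$ is a sum of terms $[p]\wedge\phi'$, and $\mathcal E([p])$ is constant. So the class of $r(\xi_2)$ is elementary.

Hence the class of $r(\phi)$ is elementary, and Proposition 5.3.2 gives $\bar\xi=\bar\phi=0$. Theorem 3.3.1 (iii) finishes the proof. ∎

### 6.3 Conclusion

By Proposition 6.2.1 we have homomorphisms
$$\mathfrak q\longrightarrow{\rm gr}\,\mathfrak l'\longrightarrow{\rm gr}\,\mathfrak o\subset{\rm Der}\,\mathfrak f .$$
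The first is surjective. The composite is injective, by Theorem 3.3.1 and Proposition 5.2.2. So the first map is an isomorphism and the second is injective. The filtration of $\mathfrak l'$ is separated, since the generators have negative weight. Therefore $\mathfrak l'\to\mathfrak l$ is an isomorphism of filtered Lie algebras.

This proves parts (i) and (ii) of Theorem 1.2.1, since lifts of defining relations of the graded algebra are defining relations of the complete filtered algebra. Part (iii) follows from the vanishing of $H^i(\mathfrak q)$ and the spectral sequence of the filtration.

It also shows that $\mathfrak u'\to\mathfrak u_\infty$ is injective. So the kernel of $\mathfrak v\to\mathfrak o$ acts trivially on $\mathbb V$. Since $\mathbb V$ has finite rank, the kernel of the outer action of $\mathfrak v$ on a single $\mathfrak p_N$ already acts trivially.

Consider the subgroup of the Tannakian group that fixes all constant variations and the fundamental Lie algebra of $X_N$. It is prounipotent, and its Lie algebra lies in that kernel. So it acts trivially on $\mathbb V$, and Theorem 1.1.1 follows by Tannakian duality. ∎

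## Appendix A Changing the cutoff

We compare the cutoffs $\beta_s=e^{-s|y_1|^2-s|y_2|^2}$ and $\beta_s=\max(1,|\det\mathbf y|)^{-s}$, for $0<s<1$. After rescaling, all sums run over $M_2(\mathbb Z)$.

**Lemma A.1.** *Let $c$ be a periodic function on $M_2(\mathbb Z)$ that vanishes on singular matrices. Suppose that one of the following holds.*

*(a) $\Phi=\Phi_1(y_1)\Phi_2(y_2)$, with $\Phi_i$ smooth away from $0$ and homogeneous of integer degree $\le-2$. The function $c$ has mean zero in $y_i$ whenever that degree is $-2$.*

*(b) $\Phi=\det(\partial)^jF$, and $c$ has mean zero if $j=0$.*

*Then $\sum c\,\Phi\,\beta_s$ converges absolutely for both cutoffs. The two sums have the same limit as $s\to0$, locally uniformly in $\tau$.*

*Proof.* Set $\Phi=0$ where it is undefined. We have $|\det\mathbf y|=|y_1|\,\delta$, where $\delta$ is the distance from $y_2$ to the line of $y_1$. Uniformly in that line, for $\rho\ge1$,
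$$\sum_{|y_2|\ge\rho}|y_2|^{-2}\min(1,\delta^{-s})=O_s(\rho^{-s}),\qquad\sum_{|y_2|\ge\rho}|y_2|^{-2}\min(1,\delta^{-1})=O(\rho^{-1}\log2\rho).$$
The first estimate, with $\rho=|y_1|$, gives absolute convergence in case (a). In case (b), let $y_-$ and $y_+$ be the shortest and the longest of $y_1,\ y_2,\ y_1+y_2$. Then $\Phi=O(|y_-|^{-1-j}|y_+|^{-3-j})$, so the same argument applies. For $j\ge1$ no cutoff is needed.

A periodic function of mean zero is a sum of first differences of periodic functions. Sum by parts in each variable for which the mean is assumed to vanish. The terms in which no difference falls on $\beta_s$ converge absolutely even without a cutoff. The other terms tend to zero one by one, so we only need a summable bound for them.

In case (a), a difference of either cutoff in $y_2$ is $O(\min(1,\delta^{-1}))$, and symmetrically in $y_1$. Bound a double difference by single differences in the longer vector. The second estimate then gives a summable bound.

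In case (b) with $j=0$, a difference of the cutoff is $O(|y_+|/|\det\mathbf y|)$. Its product with $F$ is $O(|y_-|^{-2}|y_+|^{-3})$, which is summable. ∎
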